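\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\title{An exponential bound for the number of periodic points of
real-analytic partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\DD{\mathbb{D}}
\def\cC{{\mathcal C}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\maketitle

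\begin{abstract}
We study diffeomorphisms whose chain recurrent set is partially hyperbolic,
with a center that splits into one-dimensional bundles. We prove that if no
invariant closed current is directed along one of these bundles, then every
real-analytic diffeomorphism in a $C^1$-neighborhood has at most
exponentially many periodic points. No genericity is assumed, and the
periodic points may be degenerate. In particular, there is an open set of
diffeomorphisms where heterodimensional connections force arbitrarily fast
growth $C^\infty$-generically, while the growth is at most exponential for
all analytic maps. The theorem also applies to robustly transitive examples,
and it fails without the condition on currents.
\end{abstract}

\section{Introduction}

In this paper we obtain an exponential bound on the number of periodic
points for every real-analytic map in a $C^1$-open class of partially
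hyperbolic diffeomorphisms. Let us call $f$ an \emph{Artin--Mazur map} if
$\#\Fix(f^n)\le e^{Cn}$ for some $C$ and all $n\ge1$. Such maps are dense
\cite{AM,Ka1}, and the question whether they are typical goes back to Smale
\cite{Sm}. In dimension one the answer is positive \cite{MMS}. In any
dimension, the weaker bound $\exp(Cn^{1+\delta})$ holds for prevalent maps
\cite{KH}.

For Baire generic smooth maps the answer is negative. Kaloshin \cite{Ka2}
showed that homoclinic tangencies make the number of periodic points exceed
any prescribed sequence. Heterodimensional cycles have the same effect. This
was proved in the $C^1$ topology by Bonatti, D\'iaz and Fisher \cite{BDF},
and in the $C^\infty$ topology by Asaoka, Shinohara and Turaev, first for
semigroup actions \cite{AST1} and then for partially hyperbolic
diffeomorphisms with one-dimensional center \cite{AST2}. Berger
\cite{Be1,Be2} found fast growth in generic parametric families as well.

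Much of the underlying bifurcation theory survives in the real-analytic
category. Tangencies of all orders are dense in the Newhouse domain
\cite{GST,MT}, and heterodimensional cycles of coindex one produce robust
heterodimensional dynamics \cite{LT}. What is lost is the possibility of
replacing a very flat return map by the identity. Asaoka \cite{As} overcame
this for area-preserving maps by means of KAM circles. The introduction of
\cite{AST2} records the analytic problem without area preservation as open.

We answer it for partially hyperbolic maps under one homological
hypothesis. The outcome is opposite to the smooth one, and it concerns
\emph{all} analytic maps, so it does not depend on the choice of an analytic
topology. Here is the setting in outline. A local and quantitative version
is stated in Section~\ref{sec:outline}.

\medskip
{\bf Partial hyperbolicity.}
Let $f$ be a $C^1$ diffeomorphism of a closed real-analytic manifold $M$,
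and let $R$ be its chain recurrent set. We assume that there is a dominated
splitting
\begin{equation}\label{eq:split}
 TM|_R=E^s\oplus E_1\oplus\dots\oplus E_k\oplus E^u,
\end{equation}
where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, and each
$E_i$ is a line bundle with an $f$-invariant orientation. We write $e_i$ for
the positive unit vector field in $E_i$.

{\bf Center cycles.}
A probability measure $\nu$ on $R$ and an index $i$ define a current
$T(\alpha)=\int\alpha(e_i)\,d\nu$ on $1$-forms. We call $T$ a \emph{center
cycle} if it vanishes on exact forms. It is \emph{invariant} if
$T(f^*\alpha)=T(\alpha)$ for all $\alpha$. The basic example is normalized
integration over the orbit of a periodic circle in $R$ tangent to $E_i$.

\begin{Mthm}
Suppose that $f$ has the splitting \eqref{eq:split} and no invariant center
cycle. Then $f$ has a $C^1$-neighborhood in which every real-analytic
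diffeomorphism $g$ satisfies
\[
 \#\{x\in M\mid g^n(x)=x\}\le e^{Cn}\qquad(n\ge1)
\]
for some constant $C=C(g)$.
\end{Mthm}

The hypothesis on cycles holds, for instance, when $R$ contains no complete
center curve. It also holds for Ma\~n\'e's robustly transitive
non-hyperbolic diffeomorphisms of $\TT^3$. Combining the theorem with
\cite{AST2} we obtain the following.

\begin{cor}\label{cor:contrast}
There is a non-empty $C^3$-open set of diffeomorphisms of $\TT^3$ with two
properties.
\begin{enumerate}
\item For any sequence of positive integers $(a_n)$, a $C^\infty$-generic
map $g$ in this set satisfies $\limsup_n\#\Fix(g^n)/a_n=\infty$.
\item Every real-analytic map in this set is an Artin--Mazur map.
\end{enumerate}
\end{cor}

Thus the theorem of \cite{AST2} has no real-analytic counterpart. The
splitting \eqref{eq:split} is the natural one in the absence of tangencies.
By Crovisier, Sambarino and Yang \cite{CSY}, a $C^1$-open and dense set of
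the diffeomorphisms far from homoclinic tangencies have a chain recurrent
set made of finitely many pieces with such a splitting, up to orientations.
Our local theorem applies to each piece. So \emph{an analytic diffeomorphism
in this set is an Artin--Mazur map unless it has an invariant center cycle},
possibly on an orientation cover (Remark~\ref{rmk:orient}).

Two questions are not settled here. We do not show that the growth rate is
at most the topological entropy. Nor do we treat individual analytic maps
with homoclinic tangencies. For those we only make an elementary observation
about generic maps, in Section~\ref{ss:tang}.

\bigskip
The proof runs as follows. Fix an analytic flow $\Phi_\tau$ which moves
points roughly along a center line. Near a fixed point of $g^n$ with center
multiplier close to $1$, the solutions $(x,\tau)$ of $\Phi_\tau(g^n(x))=x$
form an analytic curve, and the fixed points are the zeros of $\tau$ on it.
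If there are $N$ zeros close together, then $|\tau|\le e^{-cN}$ near them.
Smallness of an analytic function spreads along a chain of discs, and each
disc divides the exponent by a constant. Hence $\tau$ remains small along a
chain of about $\log N$ discs. This use of Jensen-type and two-constants
inequalities is classical; see \cite{IY} for an application to differential
equations. To get an exponential bound on $N$ we must show that the chain
has only $O(n)$ discs. Two points make this possible.
\begin{itemize}
\item In $M$ the discs may be exponentially small. We measure them instead
by the \emph{sum of the lengths of their $n$ iterates}. A weighted inverse
function theorem shows that in this metric they have a size independent of
$n$. No center manifold is used, since center manifolds need not be
analytic.
\item An arc of almost periodic points has length $O(n)$ in the same metric.
This follows from the absence of invariant cycles, by a version of
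Sullivan's duality between cycles and transverse forms \cite{Su}.
\end{itemize}

The paper is arranged as follows. Section~\ref{sec:prelim} collects the
tools. Section~\ref{sec:outline} states the precise theorem and deduces it
from two propositions. These are proved in Sections~\ref{sec:discs} and
\ref{sec:chain}. Section~\ref{sec:examples} contains criteria, examples and
the proof of Corollary~\ref{cor:contrast}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

From now on $M$ is a real-analytic $d$-manifold with a smooth Riemannian
metric, not necessarily compact, and $U\subset M$ is compact. We work with
$C^1$ embeddings into $M$ of a fixed compact neighborhood of $U$. For such a
map $g$ put
\[
 \Fix(g^n,U)=\{x\mid g^j(x)\in U\text{ for }0\le j<n,\ g^n(x)=x\}.
\]

By translating and rescaling finitely many analytic charts, we choose for
each $x\in U$ an analytic parametrization $\vphi_x$ of a small neighborhood
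of $x$ by the unit ball of $\RR^d$, with $\vphi_x(0)=x$. We identify $T_xM$
with $\RR^d$ through $D\vphi_x(0)$. The two resulting norms are uniformly
equivalent.

\begin{dfn}
Let $0<\rho<1$. An analytic embedding $g$ is \emph{$\rho$-analytic} if, for
each $x\in U\cap g^{-1}(U)$, the germ $\vphi_{g(x)}^{-1}\circ g\circ\vphi_x$
extends to a holomorphic map from the ball of radius $\rho$ in $\CC^d$ to
the unit ball.
\end{dfn}

By compactness, each analytic embedding is $\rho$-analytic for some $\rho$.

\subsection{Pseudo-orbits and their splittings}

Fix a $C^1$ embedding $f$. A \emph{periodic $\eps$-pseudo-orbit} is a
periodic sequence $(x_j)_{j\in\ZZ}$ with $\dist(f(x_j),x_{j+1})<\eps$. Let
$R=R(f,U)$ be the set of points which, for every $\eps>0$, lie on a periodic
$\eps$-pseudo-orbit contained in $U$. If periodic $\eps_l$-pseudo-orbits in
$U$ accumulate at $x$ and $\eps_l\to0$, then $x\in R$: it suffices to
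replace their points nearest to $x$ by $x$. It follows that $R$ is compact
and invariant, and that the next lemma holds.

\begin{lemma}\label{lem:chain}
For each neighborhood $V$ of $R$ there is $\eps>0$ such that all periodic
$\eps$-pseudo-orbits contained in $U$ lie in $V$.
\end{lemma}

Suppose that $R\subset\Int U$ and that $R$ has the splitting
\eqref{eq:split}. Extend the bundles and the unit fields $e_i$ continuously
to a neighborhood of $R$. We use the persistence of dominated splittings in
the following standard form, which comes from the cone field criterion (see
\cite[Appendix~B]{BDV}).

\begin{lemma}\label{lem:split}
There are $K\ge1$ and $0<\lambda<1$ such that, for each small $\delta>0$,
there are a neighborhood $V$ of $R$ and $\eps>0$ with the following
property. Let $x_j\in V$, $j\in\ZZ$, and let $g_j$ be maps $\eps$-close to
$f$ in the $C^1$ sense near $x_j$, with $g_j(x_j)=x_{j+1}$. Put
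\[
 A_j=Dg_j(x_j),\qquad A_j^m=A_{j+m-1}\cdots A_j .
\]
Then $\|A_j^{\pm1}\|\le K$, and the sequence $(A_j)$ has a unique invariant
splitting $\delta$-close to the extension of \eqref{eq:split}. For this
splitting the following hold.
\begin{enumerate}
\item The projections onto sums of its bundles have norm at most $K$. The
maps $A_j$ preserve the orientations of the center lines.
\item $\|A_j^m|_{E^s}\|\le K\lambda^m$ and
$\|(A_j^m)^{-1}|_{E^u}\|\le K\lambda^m$ for $m\ge0$.
\item Let $E^-$ and $E^+$ be the sums of the bundles before and after $E_i$.
Then, for $m\ge0$,
\[
 \|A_j^m|_{E^-}\|\le K\lambda^m\|A_j^m|_{E_i}\|,\qquad
 \|(A_j^m)^{-1}|_{E^+}\|\le K\lambda^m\|(A_j^m)^{-1}|_{E_i}\|.
\]
\end{enumerate}
\end{lemma}

By uniqueness, the splitting is periodic when $(x_j,A_j)$ is periodic.

\subsection{Center cycles}

Invariant center cycles on $R$ are defined as in the introduction. The next
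lemma is Sullivan's argument \cite{Su}, with invariance added.

\begin{lemma}\label{lem:dual}
If no invariant center cycle is directed by $e_i$, then there are a smooth
function $H$ and a smooth $1$-form $\alpha$ such that
\[
 (dH+f^*\alpha-\alpha)(e_i)\ge2\quad\text{on }R.
\]
\end{lemma}

\begin{proof}
The functions $(dH+f^*\alpha-\alpha)(e_i)$ form a linear subspace of
$C^0(R)$. Suppose that it misses the open convex cone of positive functions.
By the Hahn--Banach and Riesz theorems, some probability measure $\nu$
annihilates it. Taking $\alpha=0$, and then $H=0$, we see that $\nu$ defines
an invariant center cycle. This is excluded. So the subspace contains a
positive function, and we rescale it.
\end{proof}

\subsection{Bounded holomorphic functions}

Let $\DD$ be the open unit disc. For $h$ holomorphic on $\DD$ put
$m(h)=\max_{|\zeta|\le1/2}|h(\zeta)|$.

\begin{lemma}\label{lem:holo}
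Let $h$ be holomorphic on $\DD$ with $|h|\le1$.
\begin{enumerate}
\item If $h$ has at least $N$ zeros in $\{|\zeta|\le1/2\}$, counted with
multiplicity, then $m(h)\le(4/5)^N$.
\item For $0<b\le1/2$ there is $\theta=\theta(b)\in(0,1)$ such that
$|h|\le\eta\le1$ on $[-b,0]$ implies $m(h)\le\eta^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximum principle, $|h|$ is at most the product of the Blaschke
factors $|\zeta-a|/|1-\bar a\zeta|$ over $N$ of its zeros $a$. Each factor
is at most $4/5$ when $|\zeta|,|a|\le1/2$. This gives the first assertion.
The second is the two-constants theorem \cite[Section~4.3]{Ra}. One takes
for $\theta$ the infimum, over $\{|\zeta|\le1/2\}\setminus[-b,0]$, of the
harmonic measure of $[-b,0]$ in $\DD\setminus[-b,0]$.
\end{proof}

\section{Main theorem and outline of the proof}\label{sec:outline}

We impose three conditions on a $C^1$ embedding $f$.

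\paragraph{Isolation.} The set $R=R(f,U)$ is contained in $\Int U$.

\paragraph{Splitting.} The set $R$ has a dominated splitting
\eqref{eq:split}. The bundles $E^s$ and $E^u$, which may be trivial, are
uniformly contracted and expanded. The bundles $E_1,\dots,E_k$ are
invariantly oriented lines.

\paragraph{Absence of cycles.} There is no invariant center cycle on $R$.

\begin{thm}\label{thm:precise}
Under these conditions, $f$ has a $C^1$-neighborhood $\cU$ with the
following property. For each $\rho\in(0,1)$ there is $C>0$ such that
\[
 \#\Fix(g^n,U)\le e^{Cn}
\]
for all $\rho$-analytic $g\in\cU$ and all $n\ge1$.
\end{thm}

The Main Theorem is the case $U=M$.

\begin{rmk}\label{rmk:orient}
Suppose that the center lines are not invariantly oriented. By
Lemma~\ref{lem:chain} we may shrink $U$ to a small neighborhood of $R$.
The choices of orientations of $E_1,\dots,E_k$ form a finite covering of a
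neighborhood of $U$. Maps $g$ close to $f$ lift to this covering, and the
lift of $f$ preserves the tautological orientations. A fixed point of $g^n$
lifts to a point fixed by the $2n$-th iterate of the lift. So the theorem
remains true if the absence of cycles is required on the covering.
\end{rmk}

We now introduce the curve of almost periodic points. Fix
$i\in\{1,\dots,k\}$ and write $e=e_i$. Take $K,\lambda$ from
Lemma~\ref{lem:split} and $H,\alpha$ from Lemma~\ref{lem:dual}. Put
\[
 \beta_g=dH+g^*\alpha-\alpha,\qquad
 \cC_\delta=\bigl\{v\in T_xM\setminus\{0\}\ \big|\
 x\text{ near }R,\ \bigl|v/|v|-e(x)\bigr|<\delta\bigr\}.
\]
First choose a small $\delta\le1/(10K)$. Next choose an analytic vector
field $Z$ close to $e$ on $R$. Such a field exists by the analytic embedding
theorem \cite{Gr} and polynomial approximation. Let $\Phi_\tau$ be its local
flow. Finally choose a neighborhood $V$ of $R$ with
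$\overline V\subset\Int U$, a number $\tau_0\in(0,1)$ and a
$C^1$-neighborhood $\cU$ of $f$, so that the following hold for $g\in\cU$.
\begin{itemize}
\item[(a)] $\beta_g(v)\ge|v|$ for all $v\in\cC_{4\delta}$ based in $V$.
\item[(b)] $Z\in\cC_\delta$ and $1/2\le|Z|\le2$ on $V$.
\item[(c)] Lemma~\ref{lem:split} applies, with this $\delta$ and $V$, to
the maps $\Phi_\tau\circ g$ with $|\tau|<\tau_0$.
\item[(d)] Each periodic sequence in $U$ whose steps are given by these maps
lies in $V$.
\end{itemize}
The last requirement can be met by Lemma~\ref{lem:chain}. None of these
choices involves $\rho$.

Let $g\in\cU$ be $\rho$-analytic and let $n\ge1$. Below, constants may
depend on the above choices and on $\rho$. They never depend on $g$, on $n$
or on the point considered. The letter $C$ denotes such a constant, whose
value may change. Define
\[
 X=\{(x,\tau)\mid |\tau|<\tau_0,\ g^j(x)\in U\text{ for }0\le j<n,\
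 g^n(x)=\Phi_{-\tau}(x)\}.
\]
The points of $X$ with $\tau=0$ correspond to $\Fix(g^n,U)$.

For $p=(x,\tau)\in X$ put $x_j=g^j(x)$ for $0\le j<n$. Put also $g_j=g$ for
$0\le j<n-1$ and $g_{n-1}=\Phi_\tau\circ g$. Extend both sequences with
period $n$. By (c) and (d), they carry the periodic splitting
$E^-\oplus E_i\oplus E^+$ of Lemma~\ref{lem:split}. Let $\hat e_j$ be the
positive unit vector of its center line at $x_j$, so that
$|\hat e_j-e(x_j)|\le\delta$. For $v\in T_{x_j}M$, let $v^c\hat e_j$ be the
center component of $v$. Since $5K\delta\le1/2$,
\begin{equation}\label{eq:vc}
 v^c\ge|v|/2\quad\text{for }v\in\cC_{4\delta},\qquad\text{hence}\qquad
 1/4\le Z(x_0)^c\le2K.
\end{equation}
The \emph{multiplier} $\mu(p)>0$ is defined by
$A_0^n\hat e_0=\mu(p)\hat e_0$. We call $p$ \emph{neutral} if
\[
 |\tau|<\tau_0/2\quad\text{and}\quad|\log\mu(p)|<\kappa,
\]
where $\kappa>0$ is a small constant fixed in Section~\ref{sec:discs}.

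The theorem rests on two propositions. The first provides discs of a
definite size.

\begin{prop}\label{prop:disc}
There are $\kappa>0$, $c_0\in(0,1)$ and $C_0>0$ with the following property.
For each neutral $p\in X$ there is an analytic curve
\[
 \gamma_p:(-1,1)\to X,\qquad
 \gamma_p(\zeta)=(x(\zeta),\tau_p(\zeta)),\qquad\gamma_p(0)=p,
\]
which is a homeomorphism onto an open subset of $X$, and such that:
\begin{enumerate}
\item $\tau_p$ extends holomorphically to $\DD$, with $|\tau_p|\le1$;
\item the curves $x_j(\zeta)=g^j(x(\zeta))$, $0\le j<n$, satisfy
\[
 x_j'(\zeta)\in\cC_{4\delta},\qquad
 c_0\le\sum_{j=0}^{n-1}|x_j'(\zeta)|\le c_0^{-1},\qquad
 |x_0'(\zeta)|\ge e^{-C_0n};
\]
\item $\gamma_p([-1/2,1/2])$ contains all points of $X$ within distance
$e^{-C_0n}$ of $p$.
\end{enumerate}
\end{prop}

The second limits how close a return map can be to the identity in the
center direction. Write $m(p)=m(\tau_p)$.

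\begin{prop}\label{prop:nonflat}
There is $C_1>0$ such that $m(p)\ge\exp(-e^{C_1n})$ for each neutral
$p\in X$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Make the above construction for each $i$ and intersect the neighborhoods
$\cU$. (If $k=0$, we only need Lemmas~\ref{lem:chain} and \ref{lem:split} to
apply to the periodic orbits of $g$.) We claim that, for a suitable $C$,
each $x\in\Fix(g^n,U)$ has at most $e^{Cn}$ points of $\Fix(g^n,U)$ within
distance $e^{-Cn}$.

Suppose first that $p=(x,0)$ is neutral for some $i$. By
Proposition~\ref{prop:disc}(3), distinct points of $\Fix(g^n,U)$ within
$e^{-C_0n}$ of $x$ give distinct zeros of $\tau_p$ in $[-1/2,1/2]$. By
Lemma~\ref{lem:holo}(1) and Proposition~\ref{prop:nonflat}, there are at
most $e^{C_1n}/\log(5/4)$ such zeros.

Suppose now that $(x,0)$ is neutral for no $i$. Then all center multipliers
of $Dg^n(x)$ are uniformly away from $1$. On $E^s$ and $E^u$, the inverse of
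$Dg^n(x)-I$ is a geometric series of norm at most $K/(1-\lambda)$. Thus
$\|(Dg^n(x)-I)^{-1}\|\le C$. By the Schwarz lemma,
$\vphi_x^{-1}\circ g^n\circ\vphi_x$ maps the complex ball of radius $\rho^n$
holomorphically into the unit ball. Its second derivative on the ball of
half this radius is at most $C\rho^{-2n}$. Hence $x$ is the only fixed point
within distance $\rho^{2n}/C$. The claim follows.

The set $U$ is covered by exponentially many sets of diameter less than
$e^{-Cn}$. By the claim, each contains at most $e^{Cn}$ points of
$\Fix(g^n,U)$.
\end{proof}

\section{Analytic discs around neutral points}\label{sec:discs}

Here we prove Proposition~\ref{prop:disc}. We regard the whole orbit as the
unknown, and weight each of its points by the center derivative.

\subsection{The linear problem}

Let $p=(x,\tau)\in X$ have multiplier $\mu$ with
$\lambda^{1/2}\le\mu\le\lambda^{-1/2}$. Put
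\[
 w_j=|A_0^j\hat e_0|\quad(0\le j<n),\qquad W=\sum_{j=0}^{n-1}w_j,
\]
and extend $(w_j)$ with period $n$. Then $w_0=1$, $W\ge1$ and
$K^{-n}\le w_j\le K^n$. Moreover $\mu/K\le w_{n-1}\le K\mu$. So all ratios
$(w_{j+1}/w_j)^{\pm1}$ are at most $K\lambda^{-1/2}$.

We complexify the tangent spaces. Consider the vectors $u=(\xi,t)$ and
$(r,z)$, where $\xi_j\in T_{x_j}M$ and $r_j\in T_{x_{j+1}}M$ for
$j\in\ZZ/n\ZZ$, and $t,z\in\CC$. Their norms are
\[
 \|(\xi,t)\|=\max\Bigl\{|t|,\ \max_j\frac{|\xi_j|}{w_j}\Bigr\},\qquad
 \|(r,z)\|_*=|z|+\sum_{j=0}^{n-1}\frac{|r_j|}{w_j}.
\]
Define a linear map $L(\xi,t)=(r,z)$ by
\begin{equation}\label{eq:L}
\begin{split}
 r_j&=\xi_{j+1}-A_j\xi_j\qquad(0\le j<n-1),\\
 r_{n-1}&=\xi_0-A_{n-1}\xi_{n-1}-tZ(x_0),\qquad z=\xi_0^c .
\end{split}
\end{equation}

\begin{lemma}\label{lem:linear}
The map $L$ is invertible, and $\|L^{-1}(r,z)\|\le K_1\|(r,z)\|_*$ for a
constant $K_1\ge1$ depending only on $K$ and $\lambda$.
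\end{lemma}

\begin{proof}
The source and the target have the same dimension, so it is enough to find a
solution of \eqref{eq:L} with the stated bound. In this proof $C$ depends
only on $K$ and $\lambda$.

Write the center components as $\xi_j^c=w_ja_j$ for $0\le j<n$. The center
part of \eqref{eq:L} reads
\[
 a_0=z,\qquad a_{j+1}=a_j+\frac{r_j^c}{w_{j+1}}\quad(j<n-1),\qquad
 tZ(x_0)^c=z-\mu a_{n-1}-r_{n-1}^c .
\]
These equations determine $a_j$ and $t$. By \eqref{eq:vc}, all of them are
bounded by $C\|(r,z)\|_*$.

Put $s_j=r_j$ for $0\le j<n-1$ and $s_{n-1}=r_{n-1}+tZ(x_0)$, and extend
periodically. Then $|s_j|\le Cw_j\|(r,z)\|_*$. It remains to solve
$\xi_{j+1}^\pm=A_j\xi_j^\pm+s_j^\pm$ in $E^\pm$. We have
$\|A_j^m|_{E_i}\|=\mu^qw_{j+m}/w_j$, where $q\le m$ is the number of
multiples of $n$ in $(j,j+m]$. Since $\mu^{\pm q}\le\lambda^{-m/2}$,
Lemma~\ref{lem:split}(3) gives
\[
 \|A_j^m|_{E^-}\|\le K\lambda^{m/2}\frac{w_{j+m}}{w_j},\qquad
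 \|(A_j^m)^{-1}|_{E^+}\|\le K\lambda^{m/2}\frac{w_j}{w_{j+m}} .
\]
Therefore the series
\[
 \xi_j^-=\sum_{m\ge0}A_{j-m}^m\,s^-_{j-m-1},\qquad
 \xi_j^+=-\sum_{m\ge1}(A_j^m)^{-1}s^+_{j+m-1}
\]
converge. They are periodic in $j$, they solve the equations, and they are
bounded by $Cw_j\|(r,z)\|_*$.
\end{proof}

Let $u_*=((w_j\hat e_j)_j,0)$. Then $Lu_*=(r,1)$, where the only possibly
non-zero entry of $r$ is $r_{n-1}=(1-\mu)\hat e_0$. Hence
\[
 \|L^{-1}(0,1)-u_*\|\le K_1K\,|1-\mu|/\mu .
\]
We now fix $\kappa\le\frac12\log(1/\lambda)$ so small that
\begin{equation}\label{eq:kappa}
 \|L^{-1}(0,1)-u_*\|\le\delta/2\qquad\text{whenever }|\log\mu|<\kappa .
\end{equation}

\subsection{The non-linear problem}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Let $p=(x,\tau)$ be neutral. Put
\[
 G_j(\xi,t)=\vphi_{x_{j+1}}^{-1}\circ g\circ\vphi_{x_j}(\xi)\quad(j<n-1),
 \qquad
 G_{n-1}(\xi,t)=\vphi_{x_0}^{-1}\circ\Phi_{\tau+t}\circ g\circ
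 \vphi_{x_{n-1}}(\xi).
\]
These maps vanish at the origin. They are holomorphic and uniformly bounded
on a complex ball of uniform radius, since $g$ is $\rho$-analytic and $\Phi$
is a fixed analytic flow. Their second derivatives are thus uniformly
bounded on a smaller ball. Define
\[
 \Psi(\xi,t)=\Bigl(\bigl(\xi_{j+1}-G_j(\xi_j,t)\bigr)_{j\in\ZZ/n\ZZ},\
 \xi_0^c\Bigr)
\]
on $B=\{\|u\|<a/W\}$, where $a>0$ is a small constant. On $B$ we have
$|\xi_j|<a$ and $|t|<a$, so $\Psi$ is well defined and holomorphic. Also
$\Psi(0)=0$ and $D\Psi(0)=L$.

For $u\in B$, the $j$-th entry of $(D\Psi(u)-L)\tilde u$ has norm at most
$Cw_j^2\|u\|\|\tilde u\|$. For $j=n-1$, where $t$ also appears, this uses the
lower bound on $w_{n-1}$. The last entry of $\Psi$ is linear. Dividing by
$w_j$ and summing, we obtain
\[
 \|(D\Psi(u)-L)\tilde u\|_*\le CW\|u\|\|\tilde u\|\le Ca\|\tilde u\| .
\]
Choose $a$ so that $\|L^{-1}D\Psi-I\|\le\delta/(4K_1)$ on $B$. By the
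contraction principle, $\Psi$ is then biholomorphic from $B$ onto a set that
contains the open $\|\cdot\|_*$-ball of radius
\[
 \sigma=\frac{a}{2K_1W}
\]
about the origin, and $\|(D\Psi)^{-1}-L^{-1}\|\le\delta/2$ on $B$.

For $\zeta\in\DD$ put $(\xi(\zeta),t(\zeta))=\Psi^{-1}(0,\sigma\zeta)$. This
vector is real for real $\zeta$, because $\Psi$ commutes with complex
conjugation. Define
\[
 x(\zeta)=\vphi_{x_0}(\xi_0(\zeta)),\qquad\tau_p(\zeta)=\tau+t(\zeta).
\]
For real $\zeta$ we have $x_j(\zeta)=\vphi_{x_j}(\xi_j(\zeta))$. If $a$ is
small, these points lie in $U$, and $|\tau_p|<\tau_0$ on $\DD$. So $\gamma_p$
takes values in $X$, and (1) holds.

Conversely, consider a point of $X$ close to some $\gamma_p(\zeta)$. Its
coordinates in the charts $\vphi_{x_j}$ form a real vector $u\in B$ with
$\Psi(u)=(0,\xi_0^c)$. By injectivity of $\Psi$, this point is
$\gamma_p(\xi_0^c/\sigma)$. Thus $\gamma_p$ is a homeomorphism onto an open
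subset of $X$. If a point of $X$ is within $e^{-C_0n}$ of $p$, its
coordinates satisfy $\|u\|\le e^{(C-C_0)n}$. Since $\sigma\ge e^{-Cn}$, for
large $C_0$ we get $u\in B$ and $|\xi_0^c|\le\sigma/2$. This proves (3).

Finally, \eqref{eq:kappa} and the estimate on $(D\Psi)^{-1}$ give
\[
 \Bigl|\frac{\xi_j'(\zeta)}{\sigma w_j}-\hat e_j\Bigr|\le\delta .
\]
So the direction of $\xi_j'(\zeta)$ is within $3\delta$ of $e(x_j)$. Since
$|\xi_j(\zeta)|<a$, a further decrease of $a$ ensures, by uniform
continuity, that
\[
 x_j'(\zeta)\in\cC_{4\delta},\qquad
 \sigma w_j/2\le|x_j'(\zeta)|\le2\sigma w_j .
\]
Now $\sum_j\sigma w_j=a/(2K_1)$ does not depend on $n$, and
$\sigma w_0\ge e^{-Cn}$. This proves (2).
\end{proof}

\section{Continuation along almost periodic arcs}\label{sec:chain}

Here we prove Proposition~\ref{prop:nonflat}. For a neutral point $p$, call
$p^+=\gamma_p(1/4)$ its \emph{successor}. By Cauchy's estimate,
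\begin{equation}\label{eq:cauchy}
 |\tau_p(\zeta)|\le m(p),\qquad|\tau_p'(\zeta)|\le4m(p)
 \qquad(0\le\zeta\le1/4).
\end{equation}

\subsection{One step}

\begin{lemma}\label{lem:step}
There are $\theta\in(0,1)$ and $C_2>0$ such that, if $p$ is neutral and
$m(p)\le e^{-C_2n}$, then $p^+$ is neutral and $m(p^+)\le m(p)^\theta$.
\end{lemma}

\begin{proof}
Differentiate the identity
$x(\zeta)=\Phi_{\tau_p(\zeta)}(g^n(x(\zeta)))$ at $\zeta=1/4$. Taking center
components with respect to the splitting at $p^+$, we get
\[
 (1-\mu(p^+))\,x'(1/4)^c=\tau_p'(1/4)\,Z(x(1/4))^c .
\]
By \eqref{eq:vc}, \eqref{eq:cauchy} and Proposition~\ref{prop:disc}(2),
\[
 |1-\mu(p^+)|\le16Ke^{C_0n}m(p).
\]
Also $|\tau_p(1/4)|\le m(p)$. Hence $p^+$ is neutral if $C_2$ is large.

Reparametrize $\gamma_p$ and $\gamma_{p^+}$ by the length element
$\sum_{j<n}|dx_j|$, with origin at $p^+$. Both curves parametrize open
subsets of $X$, and along both $x_0$ moves in the direction of the cone
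$\cC_{4\delta}$. So the set of parameters where they agree is open. It is
also closed and contains the origin. Thus they agree wherever both are
defined.

The arc $\gamma_p([0,1/4])$ has length at least $c_0/4$. For $b=c_0^2/4$,
the arc $\gamma_{p^+}([-b,0])$ has length at most $c_0/4$. Both end at
$p^+$, so the second is contained in the first. It follows that
$|\tau_{p^+}|\le m(p)$ on $[-b,0]$. Lemma~\ref{lem:holo}(2) completes the
proof.
\end{proof}

\subsection{The number of steps}

The absence of invariant cycles enters only through the next lemma. We may
increase $C_2$ without affecting Lemma~\ref{lem:step}.

\begin{lemma}\label{lem:length}
If $C_2$ is large enough, there is $C_3>0$ with the following property. Let
$p_0,\dots,p_{N-1}$ be neutral points, each the successor of the previous
one, with $m(p_l)\le e^{-C_2n}$ for all $l$. Then $N\le C_3n$.
\end{lemma}

\begin{proof}
Concatenate the arcs $\gamma_{p_l}|_{[0,1/4]}$, $0\le l<N$. Let $\Gamma_0$
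be the projection of this path to $M$, and put $\Gamma_j=g^j\circ\Gamma_0$
for $0\le j\le n$. For $j<n$, the path $\Gamma_j$ lies in $V$ by (d) and is
tangent to $\cC_{4\delta}$. By (a) and Proposition~\ref{prop:disc}(2),
\begin{equation}\label{eq:tele}
 \frac{Nc_0}{4}\le\sum_{j=0}^{n-1}\int_{\Gamma_j}\beta_g
 =\sum_{j=0}^{n-1}\int_{\Gamma_j}dH
 +\int_{\Gamma_n}\alpha-\int_{\Gamma_0}\alpha .
\end{equation}
The equality holds because the integrals of $g^*\alpha-\alpha$ telescope.
The sum on the right is at most $2n\max_U|H|$.

On the $l$-th arc, $\Gamma_n$ is given by
$y(\zeta)=\Phi_{-\tau_{p_l}(\zeta)}(x(\zeta))$. Since $\alpha$ and $\Phi$ are
smooth, \eqref{eq:cauchy} gives
\[
 |\alpha(y')-\alpha(x')|\le C\bigl(|\tau_{p_l}|\,|x'|+|\tau_{p_l}'|\bigr)
 \le Cm(p_l).
\]
This is at most $c_0/2$ when $C_2$ is large. Then the last two integrals in
\eqref{eq:tele} differ by at most $Nc_0/8$. We conclude that
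$Nc_0/8\le2n\max_U|H|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonflat}]
Put $p_0=p$, and put $p_{l+1}=p_l^+$ as long as $m(p_l)\le e^{-C_2n}$. By
Lemma~\ref{lem:step}, all these points are neutral and
$m(p_l)\le m(p)^{\theta^l}$. By Lemma~\ref{lem:length}, the process stops at
some index $N\le C_3n$. At that index
\[
 e^{-C_2n}<m(p_N)\le m(p)^{\theta^N}.
\]
Hence $m(p)>0$ and $\log(1/m(p))\le C_2n\,\theta^{-C_3n}\le e^{C_1n}$ for a
suitable $C_1$.
\end{proof}

This completes the proof of Theorem~\ref{thm:precise}.

\section{Examples}\label{sec:examples}

\subsection{Two criteria for the absence of cycles}

A \emph{complete center curve} is a $C^1$ map $\ell:\RR\to R$ with
$\ell'=e_i\circ\ell$ for some $i$.

\begin{prop}\label{prop:criteria}
Assume the isolation and splitting conditions. There is no invariant center
cycle in either of the following cases.
\begin{enumerate}
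\item The set $R$ contains no complete center curve.
\item The manifold $M=U$ is closed, $1$ is not an eigenvalue of $f^*$ on
$H^1(M;\RR)$, and for each $i$ some smooth closed $1$-form is positive on
$e_i$ over $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ be an invariant center cycle, given by $\nu$ and $e_i$.

For (1), embed $M$ in a Euclidean space. As $T$ vanishes on exact forms,
$\nu$ is a stationary solution of the continuity equation for the bounded
field $e_i$. The superposition principle \cite[Theorem~8.2.1]{AGS} then
gives, for each $S>0$, a probability measure on the integral curves of $e_i$
defined on $[-S,S]$, whose marginal at every time is $\nu$. Almost every such
curve lies in $R$ at all rational times, hence at all times. Letting
$S\to\infty$ and using the Arzel\`a--Ascoli theorem, we find a complete
center curve.

For (2), note that $T$ induces a functional on $H^1(M;\RR)$ which vanishes
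on the image of $f^*-I$. This image is the whole space. So $T$ vanishes on
all closed forms, including one that is positive on $e_i$. This is
impossible.
\end{proof}

Ma\~n\'e's diffeomorphisms of $\TT^3$ \cite{Ma} (see also
\cite[Chapter~7]{BDV}) illustrate the second case. They are obtained by
deforming a hyperbolic automorphism with three distinct positive eigenvalues
along the lines of its middle eigendirection. That direction remains the
center bundle, so a constant form is positive on it. These maps are robustly
transitive and non-hyperbolic, and $R=\TT^3$. By the Main Theorem, all
analytic diffeomorphisms $C^1$-close to them are Artin--Mazur maps.

\subsection{Generic fast growth with no analytic representative}

\begin{proof}[Proof of Corollary~\ref{cor:contrast}]
In \cite{AST2} a $C^3$-open set $\cW$ is defined by means of a blender and
two heteroclinic orbits with opposite signatures. The main theorem of that
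paper states that, for each sequence $(a_n)$, a $C^\infty$-residual subset
of $\cW$ satisfies $\limsup_n\#\Fix(g^n)/a_n=\infty$.

Section~7.2 of \cite{AST2} exhibits partially hyperbolic elements of $\cW$
of the form
\[
 F(x,y)=(Bx,f_x(y)),\qquad(x,y)\in\TT^2\times(\RR/10\ZZ),
\]
with $B$ a hyperbolic automorphism and with center direction $\partial_y$.
Over four rectangles of $\TT^2$, the map $f_x$ is one of four fixed
orientation-preserving circle diffeomorphisms. Two of them are only required
to have suitable repeller--attractor pairs in $(-2,2)$. The other two may be
taken equal to $0.99(y\pm4)\mp4$ on $[-4,4]$. Elsewhere the family $f_x$ is
arbitrary, provided that $B$ is replaced by a large power.

We can therefore choose the four maps with lifts sending $J=[-9/2,9/2]$ into
its interior. Lifts of orientation-preserving circle diffeomorphisms with
this property form a convex set. So a partition of unity gives a family in
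which every $f_x$ has it. Then $F$ maps $\TT^2\times J$ into its interior,
and its chain recurrent set misses $\TT^2\times\partial J$. A complete curve
tangent to $\partial_y$ covers a whole circle and meets
$\TT^2\times\partial J$. By Proposition~\ref{prop:criteria}(1), the Main
Theorem applies to $F$. If $\cU$ is the open neighborhood that it provides,
then $\cU\cap\cW$ is the required set.
\end{proof}

\subsection{The condition on cycles cannot be dropped}

Let $f=B\times\mathrm{Id}$ on $\TT^2\times(\RR/\ZZ)$, with $B$ hyperbolic.
It has the splitting \eqref{eq:split}. The circle over a fixed point of $B$
carries an invariant center cycle and consists of fixed points. Counting
only hyperbolic points does not restore the uniform bound of
Theorem~\ref{thm:precise}. Indeed, the maps
\[
 (x,y)\mapsto\bigl(Bx,\ y+e^{-N^2}\sin(2\pi Ny)\bigr)
\]
converge to $f$ on every complex strip as $N\to\infty$, and have at least
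$2N$ hyperbolic fixed points.

\subsection{A remark on maps with tangencies}\label{ss:tang}

Without domination Lemma~\ref{lem:linear} fails, and our method gives no
bound for an individual map. A generic bound does hold in one natural
topology, for a simple reason taken from the theory of polynomial-like maps
\cite{DS}.

Let $1<r_\infty\le\infty$ and $U=[-1,1]^d$. Let $\cO$ be the space of
holomorphic maps from the polydisc of radius $r_\infty$ in $\CC^d$ to
$\CC^d$ that are real at real points. Give it the topology of uniform
convergence on compact sets.

\begin{prop}
For each $g$ in an open and dense subset of $\cO$ there is $C$ with
$\#\Fix(g^n,U)\le e^{Cn}$ for all $n\ge1$.
\end{prop}

\begin{proof}
Take $f\in\cO$ and $1<r_1<r_2<r_3<r_\infty$. Put
$P(z)=((z_l/r_2)^N)_{l=1}^d$. For large $N$, the map $f+P$ is as close to $f$
as we wish on the polydisc of radius $r_1$. Let $g\in\cO$ differ from $f+P$
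by less than $1$ on the closed polydisc of radius $r_3$. Consider the $dn$
equations
\[
 g(z^{(j)})-z^{(j+1)}=0\qquad(j\in\ZZ/n\ZZ)
\]
in the polydisc of radius $r_3$ in $\CC^{dn}$. On the face
$|z_l^{(j)}|=r_3$, the monomial $(z_l^{(j)}/r_2)^N$ dominates the rest of the
equation with index $(j,l)$, once $N$ is large independently of $n$. By
Rouch\'e's theorem in several variables, the system has $N^{dn}$ solutions
counted with multiplicity. Since $r_1<r_\infty$ is arbitrary, these open sets
of maps $g$ have dense union.
\end{proof}

So Kaloshin's genericity theorem does not hold in $\cO$ either. Unlike the
Main Theorem, this fact depends on the topology, since the perturbation is
large far from the real domain.

\end{document}
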